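\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\epsilon}
\newcommand{\p}{\partial}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\sech}{sech}

\begin{document}
\title[Failure of the Strong Comparison Principle]
{Failure of the Strong Comparison Principle for $p$-harmonic functions on Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{strong comparison principle, $p$-harmonic functions, degenerate elliptic equations}

\begin{abstract}
We construct two distinct, ordered $p$-harmonic functions that coincide on an open set. For $p\ne2$ close to $2$ and in sufficiently high dimension, the underlying Riemannian metric is smooth and arbitrarily close to the Euclidean one. With a bounded measurable, uniformly elliptic metric, such functions exist for every $p\neq2$ and every $n\ge3$. Thus the non-vanishing of the gradient cannot be dropped from the strong comparison principle of Capogna and Zhou \cite{CZ} for $C^1$ solutions, even when the vector fields span the tangent space.
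\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega=(-1,1)^n$, with points written as $(x,y,t)\in\R\times\R^{n-2}\times\R$. By a \emph{metric} on $\Omega$ we mean a measurable field $g$ of symmetric matrices whose eigenvalues lie between two positive constants. For $1<p<\infty$, a continuous function $u\in W^{1,p}_{loc}(\Omega)$ is $p$-harmonic for $g$ if it is a weak solution of
\begin{equation}\label{PDE}
\dv \mathcal A(\nabla u)=0,\qquad
\mathcal A(\xi)=\sqrt{\det g}\;(g^{-1}\xi\cdot\xi)^{\frac{p-2}2}\,g^{-1}\xi .
\end{equation}
This is the equation $\sum_jX_j^*(|Xu|^{p-2}X_ju)=0$ for the vector fields given by the columns of $(\det g)^{1/2p}g^{-1/2}$.

The strong comparison principle states that two solutions $u\le v$ which agree at one point agree everywhere. When the gradient of one solution does not vanish, it was proved by Tolksdorf \cite{Tolksdorf} in Euclidean space and by Capogna and Zhou \cite{CZ} for smooth H\"ormander vector fields. We show that without this hypothesis the principle is false.

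\begin{thm}[Smooth metrics]\label{main}
There exist $n_0\in\mathbb N$ and $\e_0>0$ with the following property. If $n\ge n_0$ and $0<|p-2|<\e_0$, then every $C^\infty(\bar\Omega)$ neighborhood of the Euclidean metric contains a metric with two $p$-harmonic functions $u,v\in C^1(\Omega)\cap C(\bar\Omega)$ such that
\begin{equation}\label{fail}
u\le v\ \text{ in }\Omega,\qquad u\not\equiv v,\qquad u=v=0\ \text{ in }\Omega\cap\{t\ge0\}.
\end{equation}
\end{thm}

The constants $n_0$ and $\e_0$ are absolute, and we have not estimated them. The theorem does not decide the case of the Euclidean metric itself. It shows that, for these $n$ and $p$, a proof in that case would have to use a property which is destroyed by arbitrarily small smooth perturbations.

In the class of equations studied in nonlinear potential theory \cite{HKM}, both restrictions disappear.

\begin{thm}[Measurable metrics]\label{rough}
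Let $n\ge3$ and $1<p<\infty$, $p\ne2$. There is a metric on $\Omega$ with two $p$-harmonic functions $u,v\in C(\bar\Omega)$ satisfying \eqref{fail}.
\end{thm}

Both theorems are proved in Section \ref{proofs}. The exponent $p=2$ has to be excluded, since Moser's Harnack inequality then applies to $v-u$.

Let us compare these statements with earlier work. In the plane the strong comparison principle holds with no assumption on the gradient. This is due to Manfredi \cite{Manfredi} for the Euclidean metric and to Alessandrini and Sigalotti \cite{AS} for Lipschitz coefficients. For $n\ge3$ the question is a well-known open problem; see for instance the introductions of \cite{Vuono,Frac}. Damascelli and Sciunzi \cite{DS}, and recently Le \cite{Le}, proved the principle across critical points for equations with a positive source term, which limits the degeneracy of $|\nabla u|^{p-2}$. A counterexample for equations with lower order terms was given by Cuesta and Tak\'a\v c \cite{CT}. We know of no earlier counterexample for the homogeneous equation \eqref{PDE}, even with measurable coefficients.

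Our function $u$ is assembled from periodic exponential solutions of increasing frequency. This scheme comes from the counterexamples to unique continuation of Pli\'s \cite{Plis} and Miller \cite{Miller}. Martio \cite{Martio} disproved unique continuation for equations of $n$-Laplace type with rough coefficients, and periodic $p$-harmonic functions were used by Wolff \cite{Wolff}. A solution vanishing on an open set does not by itself contradict the comparison principle, because it changes sign. To obtain an ordered pair we make the amplitude of $u$ rise and fall many times on its way to zero. The difference $v-u$ then solves an equation with layers of very high and very low conductivity $|\nabla u|^{p-2}$, and it decays faster than $u$ (Lemma \ref{damp}).

The hardest part is to produce such a $u$ while keeping the metric smooth, and this is the content of Lemma \ref{chains}. There we find exact Euclidean solutions along which the rate of decay increases, and others along which growth turns into decay. For harmonic functions both are impossible, by logarithmic convexity. We obtain them from a finite dimensional system which governs the equation as $p\to2$, and which becomes explicit in high dimension through the central limit theorem.

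\section{Damping of the difference of two solutions}

We first reduce the construction of a metric to that of a flux.

\begin{defn}
A $C^1$ function $u$ and a vector field $\sigma$ form an \emph{admissible pair}, with constant $C$, if $\dv\sigma=0$ in the sense of distributions and
\[
|\sigma|\le C|\nabla u|^{p-1},\qquad \sigma\cdot\nabla u\ge C^{-1}|\nabla u|^p\quad\text{a.e.}
\]
\end{defn}

\begin{lem}\label{metric}
If $(u,\sigma)$ is admissible, then there is a metric for which $\mathcal A(\nabla u)=\sigma$. Where $\nabla u\neq0$, this metric is a smooth function of $\nu=\nabla u/|\nabla u|$ and $s=\sigma/|\nabla u|^{p-1}$, and it is Euclidean if $s=\nu$.
\end{lem}

\begin{proof}
Put $g=I$ where $\nabla u=0$. Elsewhere put
\[
g^{-1}=\frac{s\otimes s}{s\cdot\nu}+(s\cdot\nu)^{\frac{p-3}{n-1}}(I-\nu\otimes\nu).
\]
Then $g^{-1}\nu=s$ and $\det g^{-1}=(s\cdot\nu)^{p-2}$.
\end{proof}

The next lemma says that a poorly conducting slab, followed by a highly conducting one, absorbs most of the difference of two solutions. We write $D=(-1,1)^{n-1}$.

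\begin{lem}[Damping]\label{damp}
Let $u,v\in W^{1,p}(\Omega)\cap C(\bar\Omega)$ be $p$-harmonic for a metric $g$, and let $w=v-u\ge0$ vanish on $\p\Omega\cap\{t>-1\}$. Let $I_1,I_2\subset(-1,1)$ be disjoint intervals of length $2r$, with $I_1$ to the left of $I_2$, and let $0\le M\le1/r$. Suppose that
\[
C_0^{-1}a_ie^{Mx}\le|\nabla u|\le C_0a_ie^{Mx}\ \text{ in }D\times I_i,\qquad
\vartheta:=\Big(\frac{a_1}{a_2}\Big)^{p-2}e^{2|p-2|M}\le r .
\]
If $w\le m$ for $t\ge\inf I_1$, where $0<m\le re^{-M}\min(a_1,a_2)$, then
\[
w\le Cr^{-1}\vartheta^{\frac1{2n+2}}\,m\qquad\text{for }t\ge\sup I_2 .
\]
Here $C$ depends only on $n,p,C_0$ and the ellipticity of $g$.
\end{lem}

\begin{proof}
Set $\Upsilon_a(s)=(a+s)^{p-2}s^2$, $\Upsilon=\Upsilon_{|\nabla u|}$ and $q=\max(2,p)$. The divergence free field $B=\mathcal A(\nabla v)-\mathcal A(\nabla u)$ satisfies
\[
B\cdot\nabla w\ge c\,\Upsilon(|\nabla w|),\qquad |B||\nabla w|\le C\,\Upsilon(|\nabla w|).
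\]
Let $k\ge0$, and let $0\le\chi\le1$ be Lipschitz and vanish near $t=-1$. Testing with $\chi^q(w-k)_+$ and using Young's inequality for $\Upsilon$ gives
\begin{equation}\label{cacc}
\int\chi^q\,\Upsilon(|\nabla(w-k)_+|)\le C\int \Upsilon\big((w-k)_+|\nabla\chi|\big).
\end{equation}

First take $k=0$, and let $\chi(t)$ increase from $0$ to $1$ across $I_1$. On both slabs $m/r\le C_0|\nabla u|$. Hence the right side of \eqref{cacc} is at most $Ca_1^{p-2}e^{|p-2|M}m^2/r$, while on $D\times I_2$ we have
\[
\Upsilon(ms)\ge c\,a_2^{p-2}e^{-|p-2|M}m^2\min(s^2,s).
\]
Thus $z=w/m$ satisfies $\int_{D\times I_2}\min(|\nabla z|^2,|\nabla z|)\le C\vartheta/r$. Since $z=0$ for $x=\pm1$, it follows that
\begin{equation}\label{L1}
\int_{D\times I_2}z\le C\int_{D\times I_2}|\nabla z|\le C(\vartheta/r)^{1/2}.
\end{equation}

Now extend $z$ by zero across the lateral boundary. Take a ball of radius $r$ centered on the middle plane of $D\times I_2$, and rescale it to $B_1$. In this ball $|\nabla u|$ is comparable to a constant $a$. The function $\tilde\Upsilon(s)=\Upsilon_a(ms/r)/\Upsilon_a(m/r)$ satisfies $s\le\tilde\Upsilon(s)\le s^q$ for $s\ge1$. Let $E_{k,\rho}=\{z>k\}\cap B_\rho$. As $0\le z\le1$, the Sobolev inequality in $W^{1,1}$ and \eqref{cacc} give
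\[
(l-k)|E_{l,\rho}|^{\frac{n-1}n}\le C(\rho'-\rho)^{-q}|E_{k,\rho'}|,\qquad l>k,\quad \tfrac12\le\rho<\rho'\le1 .
\]
De Giorgi's iteration yields
\[
\sup_{B_{1/2}}z\le k+C|E_{k,1}|^{1/n}\le k+C\big(\|z\|_{L^1(B_1)}/k\big)^{1/n}.
\]
Choosing $k=\|z\|_{L^1(B_1)}^{1/(n+1)}$ and using \eqref{L1}, we obtain the desired bound on the middle plane. The weak comparison principle extends it to all larger $t$.
\end{proof}

\section{The averaged system}\label{avg}

In this section and the next we write $p=2+\varsigma\e$, with $\varsigma=\pm1$ and $\e>0$. Let $J$ be a large odd integer and let $y\in\R^2\times\R^J\times\R^J$. Fix a unit vector $e_0$ in the first factor, and let $e_{1j},e_{2j}$ be the standard bases of the other two. Given $b_1,b_2\in\R^2$ with $|b_i|\le1/4$, set
\[
\xi_{ij}=b_i+\sqrt{1-|b_i|^2}\,e_{ij},\qquad\theta_{ij}=\xi_{ij}\cdot y,\qquad\theta_0=e_0\cdot y .
\]
The unit vectors $\xi_{ij},e_0$ are linearly independent. We regard functions of $\theta\in\mathbb T^{2J+1}$ as functions of $y$, and $\E$ denotes the mean over the torus. We use three orthonormal \emph{modes},
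\[
h_i=\sqrt{2/J}\sum_{j=1}^J\cos\theta_{ij}\quad(i=1,2),\qquad h_3=\sqrt2\cos\theta_0,
\]
and call the first two \emph{packets}. When a mode is not needed we drop its phases.

All scalar functions on the torus will be \emph{symmetric}: they are even in $\theta$, change sign when $\pi$ is added to all phases, and are invariant under permutations within each packet. On such functions
\begin{equation}\label{gap}
-\Delta_y=1\ \text{ on }{\rm span}(h_1,h_2,h_3),\qquad-\Delta_y\ge\tfrac32\ \text{ on its orthogonal complement}.
\end{equation}
Indeed, $|\sum k_{ij}\xi_{ij}+k_0e_0|^2$ is at least $15/8$ if $\sum k_{ij}^2\ge2$, and at least $1+k_0^2-|k_0|/2$ if $\sum k_{ij}^2=1$.

Let $h=h_A=\sum A_ih_i$ and $Q=h^2+|\nabla h|^2$. For a unit vector $\eta\in\R^2$ the function $u=e^{\eta\cdot(x,t)}h$ is harmonic, and
\[
\frac{D^2u(\nabla u,\nabla u)}{|\nabla u|^2}=e^{\eta\cdot(x,t)}\big(h+N(h)\big),\qquad N(h)=\tfrac12\nabla\log Q\cdot\nabla h .
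\]
We define $F_i(A)$ by
\begin{equation}\label{F}
A_iF_i(A)=\E[N(h)h_i]=\tfrac12\E\big[(hh_i-\nabla h\cdot\nabla h_i)\log Q\big].
\end{equation}
Shifting the phases of one mode by $\pi$ shows that $F_i$ is even in each $A_j$. It is also homogeneous of degree zero, so it is a function of
\[
s=\frac{A_2^2}{A_1^2+A_2^2},\qquad\omega=\frac{A_3^2}{|A|^2}.
\]
We will always have $\omega\le1/2$. Given real numbers $d_i$, called \emph{detunings}, put $G_i=d_i-\varsigma(1+F_i)$. The \emph{averaged system} with parameter $\gamma\in(-\infty,\infty]$ is
\begin{equation}\label{ODE}
A_i''=(\gamma+G_i(A))A_i\quad\text{if }\gamma<\infty,\qquad\quad
A_i'=-\tfrac12G_i(A)A_i\quad\text{if }\gamma=\infty .
\end{equation}
By homogeneity it induces a flow on the unit sphere of the variable $Z=(A,A')$, respectively $Z=A$. Rest points and invariant manifolds always refer to this flow.

\begin{defn}
An \emph{equilibrium} is a unit vector $A$ such that $Q>0$ on the torus and one of the following holds:
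\begin{enumerate}
\item[(a)] $A$ consists of one packet, which we denote by its data $(b,d)$;
\item[(b)] $A$ consists of one packet $h_i$ and the mode $h_3$, with $G_i=G_3$ and $\p_\omega(G_3-G_i)\ne0$.
\end{enumerate}
Its \emph{rate} is $\gamma+G_i(A)$. If the rate is positive, the equilibrium determines a \emph{decaying} rest point and, for $\gamma<\infty$, a \emph{growing} one. An orbit joining two such rest points is \emph{good} if both are hyperbolic and the unstable manifold of the first meets the stable manifold of the second transversally along it.
\end{defn}

Note that $\nabla h=0$ only where all phases are multiples of $\pi$. Since $J$ is odd, $Q>0$ is automatic in case (a). In case (b) it excludes only finitely many values of $\omega$.

\subsection*{The limit $J\to\infty$}
Let $\zeta_i,\zeta_i'$ be standard Gaussian variables, independent of each other and of $\theta_0$. By the central limit theorem, the quantities in \eqref{F} converge jointly in law to those obtained from
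\begin{equation}\label{gauss}
\begin{aligned}
h&=A_1\zeta_1+A_2\zeta_2+\sqrt2A_3\cos\theta_0,\\
Q&=h^2+\big|A_1\zeta_1'b_1+A_2\zeta_2'b_2+\sqrt2A_3\sin\theta_0\,e_0\big|^2+\sum_{i=1,2}A_i^2(1-|b_i|^2).
\end{aligned}
\end{equation}
For finite $J$ and $|A|=1$ we have $Q\ge c\min_iJ^{-1}\sum_j\sin^2\theta_{ij}$. By the arithmetic-geometric mean inequality, each negative moment of $Q$ stays bounded as $J\to\infty$. So do the moments of $h_i$ and $\nabla h_i$. We may therefore differentiate under the mean in \eqref{F} and pass to the limit. Dividing by $A_i$ and passing to the variables $A_j^2$ costs finitely many derivatives. Hence $F_i(s,\omega)$ converges in $C^m$, for every $m$, to the smooth function defined by \eqref{F} and \eqref{gauss}.

In this limit, for a single packet with parameter $b$ and $|A|=1$, set
\[
\Psi(b,\omega)=-\tfrac12\E[Q\log Q],\qquad K(b,\omega)=\E[\p_\omega(h^2)\log Q],\qquad H(b)=\E[h^2\log Q]\big|_{\omega=0},
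\]
\[
\Theta=\p_\omega\Psi+K,\qquad\Lambda=(1-\omega)\Theta+\Psi .
\]

\begin{lem}\label{limit}
In the limit $J=\infty$ the following hold, with errors measured in any $C^m$ norm.
\begin{enumerate}
\item[(i)] $(1-\omega)(F_2-F_1)=\Psi(b_2,\omega)-\Psi(b_1,\omega)+O(|b_2-b_1|^2)$. At $s=0$ one has $F_3-F_1=\Theta(b_1,\omega)$. If $b_1=b_2$, then the $F_i$ do not depend on $s$.
\item[(ii)] If $\omega=0$, then $F_1=F_1|_{s=0}+s\,(H(b_2)-H(b_1))+O(|b_2-b_1|^2)$.
\item[(iii)] $K=\omega\,k(b)+O(\omega^2)$ for a smooth function $k$. There is $b_0$, with $|b_0|<1/4$, such that $\nabla H(b_0)\ne0$, $\p_\omega\Theta(b_0,0)<0$, and $\Lambda(\cdot,0),k$ are local coordinates at $b_0$.
\end{enumerate}
\end{lem}

\begin{proof}
On the sphere $|A|=1$ we have $\E Q=2$, so \eqref{F} gives
\[
\sum_iF_i\,d(A_i^2)=d\hat\Psi+\E[d(h^2)\log Q],\qquad\hat\Psi=-\tfrac12\E[Q\log Q].
\]
The variable $\p_sh$ is a centered Gaussian independent of $(h,Q)$. Hence $(1-\omega)(F_2-F_1)=\p_s\hat\Psi$. The law of $(h,Q)$ depends on $s,b_1,b_2$ only through the covariance $\mathcal C=(1-s)b_1\otimes b_1+s\,b_2\otimes b_2$, and our means are smooth in $\mathcal C$. This proves (i). For $\omega=0$, \eqref{F} also gives $(1-s)F_1+sF_2=\hat\Psi+\E[h^2\log Q]$, and (ii) follows.

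For (iii), put $m=|b|^2$ and $\mu=(b\cdot e_0)^2$. At $\omega=0$ the variable $h$ is a standard Gaussian and $Q=R+mX$, where $R=1+h^2$ and $X=\zeta'^2-1$. Since $\E X=0$,
\[
\frac{dH}{dm}=\E\frac{h^2X}{Q}=-m\,\E\frac{h^2X^2}{QR}<0\qquad(m>0).
\]
Let $\beta(m)=\E[\zeta'^2/Q]$. Gaussian integration by parts gives $d\hat\Psi=-\beta\; b\cdot(d\mathcal C)b$ at $\mathcal C=b\otimes b$. Thus $\Psi(b,0)=\Psi_0(m)$ with $\Psi_0'=-m\beta$.

Let $z$ be the $e_0$-component of the vector in \eqref{gauss}, and let $\Delta=\p_h^2+\p_z^2$. The third mode shifts $(h,z)$ by $\sqrt{2\omega}(\cos\theta_0,\sin\theta_0)$. Averaging a function over this shift applies the operator
\[
1+\tfrac\omega2\Delta+\tfrac{\omega^2}{16}\Delta^2+O(\omega^3),
\]
whereas a Gaussian shift of the same covariance has $\omega^2/8$ in the third term. Averaging against $\sqrt{2/\omega}\cos\theta_0$ applies $\p_h+\frac\omega4\p_h\Delta+O(\omega^2)$. With $f=h\log Q$ we therefore have
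\[
K=\E[\sqrt{2/\omega}\,f\cos\theta_0]-\E[\p_hf]=-\tfrac\omega4\E[\p_h\Delta f]+O(\omega^2).
\]
Integrating by parts in $h$, and using $\E X^2=2$, we find
\[
k=-\frac12\E\frac{h^2R}Q+\mu\,\E\frac{h^2\zeta'^2}{Q^2}
=-\frac12+c_1(\mu-m^2)+O(m^3+\mu m),\qquad c_1=\E\frac{h^2}{R^2}.
\]
To first order in $\omega$, the third mode acts on $\Psi$ as the change of covariance $\omega(e_0\otimes e_0-b\otimes b)$. Hence $\Theta(b,0)=(m^2-\mu)\beta$, and with $I_j=\E R^{-j}$,
\[
\Lambda(b,0)=\Psi_0(0)+I_1\big(\tfrac12m^2-\mu\big)+O(m^3+\mu m).
\]
At $\mu=0$ the Jacobian $\p(\Lambda,k)/\p(m,\mu)$ equals $-c_1I_1m+O(m^2)$, which is nonzero for small $m>0$.

Finally, $\Delta^2(Q\log Q)=32Q^{-3}$ when $Q=1+h^2+z^2$. Comparison with the Gaussian shift gives $\Psi(0,\omega)=\Psi_0(\omega)+I_3\omega^2+O(\omega^3)$. Integration by parts gives $I_2=1/2$ and $4I_3=1+I_1$, so
\[
\p_\omega\Theta(0,0)=-I_1+2I_3-\tfrac12=-\tfrac12I_1<0 .
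\]
Since $(m,\mu)$ are local coordinates where $0<\mu<m$, any $b_0$ with $0<\mu\ll m\ll1$ will do.
\end{proof}

We fix such a $b_0$. Our first orbit turns growth into decay.

\begin{lem}[Crest]\label{crest}
There is $a>0$ such that the following holds for all large $J$. For $(b_1,d_1)=(b_0,0)$ and suitable $b_2,d_2$ and $\gamma<\infty$, the system \eqref{ODE} for two packets has a solution $A$, nowhere zero, with $A_1$ odd and $A_2$ even. It converges to the decaying rest point of the packet $(b_0,0)$, which is hyperbolic and has rate larger than $a^2/2$. In the product of $S^3$ with the $\gamma$-axis, the family of stable manifolds of this rest point meets $\{A_1=A_2'=0\}$ transversally at the initial point of $A$.
\end{lem}

\begin{proof}
For small $a$ choose $b_2=b_0+O(a^2)$ with $\varsigma(H(b_2)-H(b_0))=6a^2$. By Lemma \ref{limit} we can choose $\gamma$ and $d_2$ so that, after multiplying time by $a$, the system is a small $C^1$ perturbation of
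\[
A_1''=(1-6s)A_1,\qquad A_2''=(4-6s)A_2 .
\]
The perturbation tends to zero as $J\to\infty$ and then $a\to0$. The assertions are stable, so it suffices to verify them for this model, in which a variation of $\gamma$ adds the same constant $c$ to both coefficients.

Write $T=\tanh\tau$ and $S=\sech^2\tau$. The two bound states $A_1=T\sech\tau$ and $A_2=S$ of the P\"oschl--Teller potential $-6S$ give $s=S$, so they solve the model. The limiting rest point is hyperbolic, with a one dimensional stable manifold.

The two surfaces lie in a four dimensional space, so we must show that they have no common tangent direction. The ratios $P=A_1/A_2=\sinh\tau$ and $B=A_2'/A_2=-2T$ solve, for $c=0$,
\[
P''+2BP'=-3P,\qquad B'+B^2=4+c-\frac6{1+P^2}.
\]
Write their variations along a common tangent vector as $\phi\cosh\tau$ and $\psi-2S\phi$. Then $\phi,\psi$ are odd, and
\[
\phi''-2T\phi'+2\psi=0,\qquad\psi'-4T\psi-2S\phi'=c .
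\]
Eliminating $\psi$, we see that the even function $Y=\phi'\sech^3\tau$ solves
\[
Y''+(6S-1)Y=-2c\sech^3\tau .
\]
Along the stable manifolds the variations of $1/P$ and of its derivative are bounded. Hence $Y$ and $Y'$ are $O(e^{-2\tau})$. The homogeneous equation has the even solution $Y_0=\cosh\tau-3\sech\tau+3\tau T\sech\tau$, and
\[
\int_0^\infty Y_0\sech^3\tau\,d\tau=1-2+\tfrac12\ne0 .
\]
Green's identity forces $c=0$. Then $Y$ is a decaying multiple of $Y_0$, so $Y=0$ and $\phi=\psi=0$.
\end{proof}

The next lemma allows us to raise the frequency of a decaying solution.

\begin{lem}[Cycle]\label{cycle}
For all large $J$ there is $d_*>0$ with the following property. Let $|d|\le d_*$, and let $\gamma\le\infty$ be such that the packet $(b_0,0)$ has rate at least $a^2/4$. Then $(b_0,0)$ is joined to $(b_0,d)$ by a sequence of good orbits between decaying rest points. Each orbit starts at the equilibrium where the previous one ends, and their number is independent of $d$ and $\gamma$.
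\end{lem}

Between two orbits the absent packet may be given new data, and the two packets may be relabeled.

\begin{proof}
Assume first that $\varsigma=1$. Adding a constant to all detunings amounts to changing $\gamma$, so we may normalize $d_3=0$ and keep track of the increase of the detuning of the packet.

\emph{Step 1: a path in the space of equilibria.} Let $J=\infty$. A packet with parameter $b$ is in equilibrium with $h_3$ at weight $\omega$ when its detuning is $-\Theta(b,\omega)$. Consider the one-form
\[
\alpha=(1-\omega)\,d\Theta+\p_b\Psi\cdot db=d\Lambda+K\,d\omega .
\]
By Lemma \ref{limit}, $(\Lambda,k,\omega)$ are coordinates near $(b_0,0)$. Let $k_1=k(b_0)$, fix $k_2<k_1$ close to $k_1$, and let $\rho$ be small. Let $(k,\omega)$ traverse, in unit time, the rectangle
\[
(k_1,\rho^3)\to(k_1,\rho)\to(k_2,\rho)\to(k_2,\rho^3)\to(k_1,\rho^3).
\]
Lift it to a path starting at $(b_0,\rho^3)$ by solving $\dot\Lambda=-K\dot\omega+\rho^3$. Then $\alpha$ is strictly positive on the path. Its endpoint $(b_e,\rho^3)$ satisfies $|b_e-b_0|=O(\rho^2)$ and
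\begin{equation}\label{gain}
\Lambda(b_0,0)-\Lambda(b_e,0)=\tfrac12(k_1-k_2)\rho^2+O(\rho^3).
\end{equation}

\emph{Step 2: the transitions.} We list them together with a scale $\vartheta$ for each. In (2)--(5) a new packet $h_2$ replaces the current packet $h_1$.
\begin{enumerate}
\item Start from the packet $(b_0,-\Theta(b_0,\rho^3))$ and add $h_3$. Here $G_3-G_1=\Theta(b_0,\rho^3)-\Theta(b_0,\omega)$ is negative for $\omega<\rho^3$ and has a simple zero at $\rho^3$. Put $\vartheta=\rho^3$.
\item Subdivide the path finely. For consecutive points $(b_1,\omega_1),(b_2,\omega_2)$ take $d_i=-\Theta(b_i,\omega_i)$ and $\vartheta=\omega_1$. By Lemma \ref{limit}(i), to first order in the step, $(1-\omega)(G_1-G_2)$ at $\omega=\omega_1$ is the value of $\alpha$ on the step. Hence $G_2<G_1$ on a thin strip $\mathcal R=\{0\le s\le1,\ |\omega-\omega_1|\le c\}$, whose width does not depend on the subdivision.
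\item Take $b_1=b_2=b_e$ and $d_2=-\Theta(b_e,0)-\rho^3$. Then $G_2<G_1$ and $G_2<G_3$ on $\mathcal R=\{0\le s\le1,\ 0\le\omega\le2\rho^3\}$, while $G_1<G_3$ at $\omega=2\rho^3$. Put $\vartheta=\rho^3$.
\item Without $h_3$, pass from $b_e$ to $b_0$ with $d_2-d_1=\Psi(b_0,0)-\Psi(b_e,0)-\rho^3$. Then $G_2-G_1=-\rho^3+O(\rho^4)<0$. Put $\vartheta=\rho^2$. The total increase of the detuning so far equals \eqref{gain} up to $O(\rho^3)$. It is positive, and we call it $2d_*$.
\item Without $h_3$, take $b_1=b_2=b_0$ and $d_2-d_1=d-2d_*$. Again $G_2<G_1$. Put $\vartheta=\rho^2$.
\end{enumerate}

\emph{Step 3: the orbits.} In each transition let $\bar G$ be the value of $G_1$ at the initial equilibrium. If $k_1-k_2$ and $\rho$ are small and $J$ is large, then $\gamma+\bar G\ge a^2/8$. Put $\omega=\vartheta W$ and $\tilde G_i=(G_i-\bar G)/\vartheta$. For a fine subdivision and large $J$, the functions $\tilde G_i(s,W)$ are bounded in $C^3$ for $W\le2$, uniformly in $\rho$. For $\gamma<\infty$ substitute
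\[
-A_i'/A_i=\sqrt{\gamma+\bar G}\,(1+\iota q_i),\qquad\iota=\frac{\vartheta}{2(\gamma+\bar G)}\le\frac{4\rho}{a^2}.
\]
After a rescaling of time, \eqref{ODE} becomes
\begin{equation}\label{slow}
\begin{aligned}
\iota\dot q_i&=q_i+\tfrac12\iota q_i^2-\tilde G_i,\qquad\qquad \dot s=-s(1-s)(q_2-q_1),\\
\dot W&=-W(1-\vartheta W)\big(q_3-(1-s)q_1-sq_2\big).
\end{aligned}
\end{equation}
The case $\gamma=\infty$ is \eqref{slow} with $\iota=0$.

We apply Fenichel's theorem \cite{Fenichel}. There is $\iota_0>0$, depending only on the $C^3$ bound, such that for $0\le\iota\le\iota_0$ the system has a locally invariant, normally repelling graph over the $(s,W)$ plane, with $q=\tilde G+O(\iota)$ in $C^1$. The graph contains the rest points and depends continuously on $\iota$ and on the data. The unstable manifold of a rest point consists of fibers, complementary to the graph, over its unstable manifold within the graph. We take $\iota_0$ small and fix $\rho$ with $4\rho/a^2\le\iota_0$.

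In (1) the flow on the graph runs from the source $W=0$ to a sink near $W=1$. In (2) and (3) the set $\mathcal R$ is forward invariant. For (3) this follows from the listed inequalities, whose margins in terms of $\tilde G$ are independent of $\rho$. For (2), consider first a step of length zero. Then the segment $W=1$ consists of rest points for every $\iota$, and $\p_W\dot W<0$ near it. So the flow enters $\mathcal R$ strictly through its two long sides. By compactness in $\iota$ and along the path, this persists for a fine subdivision and large $J$.

In both cases the side $s=0$ contains a saddle near $W=1$, and the side $s=1$ contains a sink which attracts that whole side. The difference $q_2-q_1$ satisfies
\[
\iota\frac{d}{d\tau}(q_2-q_1)=(1+O(\iota))(q_2-q_1)-(\tilde G_2-\tilde G_1).
\]
It is bounded, and $\tilde G_2<\tilde G_1$ on $\mathcal R$. Hence it is negative and bounded away from zero along any orbit that stays in $\mathcal R$ for all later times. The unstable curve of the saddle therefore reaches the sink. The same argument gives an orbit from the source $s=0$ to the sink $s=1$ in (4) and (5).

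Each orbit ends at a sink of the flow on the graph, so the intersection of the invariant manifolds of \eqref{slow} is transversal. The variables in \eqref{slow} are coordinates on the sphere where no amplitude vanishes. At a rest point where the mode $j$ is absent and the mode $i$ is present, the mode $j$ contributes the eigenvalues $\sqrt{\gamma+G_i}\pm\sqrt{\gamma+G_j}$ on the sphere, or $(G_i-G_j)/2$ if $\gamma=\infty$. These have the same signs as the corresponding eigenvalues in \eqref{slow}. Thus the rest points are hyperbolic on the sphere, the invariant manifolds have the same dimensions in both descriptions, and the orbits are good. Once $J$ is fixed, an arbitrarily small change of the detunings in (1) and (2) ensures $Q>0$ at the equilibria, and we compensate for it in (5).

\emph{Step 4: the case $\varsigma=-1$.} Change the sign of all detunings. Then each $G_i$ changes sign. The sets $\mathcal R$ become backward invariant and the sinks become sources. The stable curve of each saddle stays in $\mathcal R$ for all times, so the argument above shows that it comes from the source. We obtain the same transitions in the opposite order, and they are good because each starts at a source. They lead from $(b_0,-d)$ to $(b_0,0)$, and it remains to add $d$ to all detunings.
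\end{proof}

From now on $J$ is fixed so that Lemmas \ref{crest} and \ref{cycle} hold for both signs $\varsigma$, and $n_0=2J+4$.

\section{Connections between $p$-harmonic waves}\label{conn}

In this section the metric is Euclidean and $n=n_0$. We multiply the wave vectors of the mode $h_i$ by $\sqrt{1+\e d_i}$. A \emph{wave} is a $p$-harmonic function $e^{\eta\cdot(x,t)}h(\theta)$ without critical points. By rotation invariance, the equation for $h$ depends on $\eta$ only through $\lambda=|\eta|^2$. It has the form
\[
\Delta_yh+\lambda h+\varsigma\e\,\mathcal N_\lambda(h)=0,
\]
where $\mathcal N_\lambda$ is a smooth map from $C^{2,1/2}$ to $C^{0,1/2}$ as long as $Q>0$. It reduces to $h+N(h)$ when $\lambda=1$ and $\e=0$.

Every equilibrium $A$ determines a wave for small $\e$. To see this, work on the torus of the modes present in $A$. By \eqref{gap} and the implicit function theorem, the component of $h$ orthogonal to the modes is a function of the other unknowns and is $O(\e)$. After division by $\e$, the remaining equations are $(\lambda-1)/\e=G_i+O(\e)$, and they are nondegenerate by the definition of an equilibrium. We obtain a locally unique normalized solution
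\begin{equation}\label{wave}
h=h_A+O(\e),\qquad\lambda=1+\e G_i(A)+O(\e^2).
\end{equation}

\begin{defn}
A \emph{connection} from a wave $W_-$ to a wave $W_+$, with constant $C$, is an entire $p$-harmonic function $u=e^{Mx}U(\theta,t)$ of class $C^1$, with $U$ symmetric, such that $|u|+|\nabla u|\le Ce^{Mx+2|t|}$ and
\begin{equation}\label{asym}
|u-W_\pm|+|\nabla(u-W_\pm)|\le Ce^{-\e|t|/C}|\nabla W_\pm|\qquad\text{for }\pm t\ge C/\e .
\end{equation}
We also require $C^{-1}\le|\nabla W_\pm|\le C$ on $\{x=t=0\}$.
\end{defn}

\begin{lem}[Persistence]\label{persist}
Consider sequences $\e\to0$ and $M\ge0$ with $(1-M^2)/\e\to\gamma\in(-\infty,\infty]$, and with convergent detunings. Along a subsequence, every good orbit of the limiting system \eqref{ODE} gives connections, with a fixed constant, between the waves of its end equilibria. These waves decay or grow in $t$ as the corresponding rest points do.

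The same holds for the orbit of Lemma \ref{crest}, for any sequence $\e\to0$ and a suitable choice of $M$ with $(1-M^2)/\e\to\gamma$.
\end{lem}

\begin{proof}
\emph{Step 1: slow variables.} Put $\kappa^2=1-M^2$ and $U=\sum A_i(t)h_i+V$, with $V$ orthogonal to the modes. Let $P$ be the projection onto the modes. The equation reads
\begin{equation}\label{split}
A''=\kappa^2A-\e P\Phi,\qquad V_{tt}+\Delta_yV+M^2V=-\e(1-P)\Phi,
\end{equation}
where
\begin{equation}\label{Phi}
\Phi=\varsigma e^{-Mx}\frac{D^2u(\nabla u,\nabla u)}{|\nabla u|^2}-\sum_id_iA_ih_i .
\end{equation}
If $\gamma<\infty$, set $\beta=0$, $\delta=\sqrt\e$ and $Z=(A,A'/\delta)$. If $\gamma=\infty$, set $\beta=\kappa$, $\delta=\e/\kappa$ and
\[
Z=e^{\kappa t}\frac{\kappa A-A'}{2\kappa},\qquad Y=e^{\kappa t}\frac{\kappa A+A'}{2\kappa}.
\]
In the latter case $\delta/\kappa\to0$, and
\[
Z'=\tfrac\delta2e^{\kappa t}P\Phi,\qquad Y'=2\kappa Y-\tfrac\delta2e^{\kappa t}P\Phi .
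\]
In both cases $\e\le\delta\to0$, and we may assume that $\beta$ converges.

Let $z=Z/|Z|$ and $f=e^{\beta t}\Phi/|Z|$. Let $z_i$ be the components of $z$ that correspond to $A_i$, and put
\[
h_z=\sum z_ih_i,\qquad f_0(z)=\varsigma\big(h_z+N(h_z)\big)-\sum d_iz_ih_i,
\]
computed with $\e=0$ and the limiting detunings. Both $z'/\delta$ and $(\log|Z|)'/\delta$ are smooth functions of $z$ and $Pf$, affine in $Pf$. For $f=f_0(z)$ the equation for $z$ is, up to $o(1)$, the flow of \eqref{ODE} in the time $\delta t$. We look for a solution with $f=f_0(z)+r$.

\emph{Step 2: solving for a given $r$.} Fix $q>n_0$, and let $\|\cdot\|_t$ be the $L^q$ norm over the torus times $[t,t+1]$. Let $\mathcal K$ be the set of symmetric $r$ with $\sup_t\|r\|_t\le\varrho$, for a small fixed $\varrho$. It is convex, and compact in the weak topology of $L^q_{loc}$.

Let $z_0$ be the given orbit. By hyperbolicity and transversality, the linearization along $z_0$ has a right inverse on bounded functions, given by an exponentially decaying kernel \cite{Palmer}. The contraction principle gives, for $r\in\mathcal K$, a solution $z$ with
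\begin{equation}\label{shadow}
\sup_t|z(t)-z_0(\delta t)|\le C\sup_t\|r\|_t+o(1).
\end{equation}
Weak convergence of $r$ implies locally uniform convergence of $z$. We recover $|Z|$ by integration from $|Z(0)|=1$, so that $|Z(t')|\le Ce^{C\delta|t-t'|}|Z(t)|$.

Next we solve for $V$ with the decaying Green's function, and for $Y$ by integrating from $+\infty$. By \eqref{gap}, the kernel for $e^{\beta t}V$ decays at a rate at least $\sqrt{2/5+\kappa^2}-\beta>1/10$. The kernel for $Y$ has size $\delta$ and decays at the rate $2\kappa\gg\delta$.

Let $j^2U$ be the collection of derivatives of $U$ of order at most two. Let $j(z)$ be the same collection for $e^{-\beta t}h_z$ at $t=0$, with $z$ frozen. Define $R$ by
\[
e^{\beta t}j^2U/|Z|=j(z)+R .
\]
Let $[R]_t$ be the norm, over the torus times $[t,t+1]$, which is $L^q$ on the second order components and $L^\infty$ on the others. The kernel bounds, interior $W^{2,q}$ estimates and \eqref{split} give $[R]_t=o(1)$, uniformly in $t$ and $r$. The ratio $|Z(t')|/|Z(t)|$ is the exponential of $\delta$ times the integral of a smooth function of $z$ and $Pf$. So the same bounds give, for two solutions of \eqref{split} of this kind,
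\begin{equation}\label{lip}
[R-R_*]_t\le o(1)\sup_{t'}e^{-\delta|t-t'|}\big(|z-z_*|(t')+\|f-f_*\|_{t'}\big).
\end{equation}

\emph{Step 3: the fixed point.} For $0<\nu\le\e$ let $\Phi_\nu$ be the right side of \eqref{Phi}, evaluated on the function $U$ of Step 2, with $\nu^2e^{2Mx-2\beta t}|Z|^2$ added to the denominator. Put
\[
\mathcal T(r)=e^{\beta t}\Phi_\nu/|Z|-f_0(z).
\]
This map is weakly continuous, because $\Phi_\nu$ is linear in the second derivatives, with coefficients continuous in the lower order ones. The trigonometric polynomial $h_z$ is not identically zero, so $Q>0$ almost everywhere. Dominated convergence and compactness in $z$ then give $\|\mathcal T(r)\|_t=o(1)$, uniformly in $t,r,\nu$. By the Schauder--Tychonoff theorem $\mathcal T$ has a fixed point in $\mathcal K$.

Letting $\nu\to0$ we obtain $u\in W^{2,q}_{loc}\cap C^1$, with $\sup_t\|r\|_t=o(1)$, which solves the equation and is smooth where $\nabla u\ne0$. Juutinen, Lindqvist and Manfredi \cite{JLM} proved that a continuous function is $p$-harmonic if it satisfies the viscosity inequalities for test functions with nonzero gradient at the contact point. Hence $u$ is $p$-harmonic. The required growth bound follows from that of $|Z|$.

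\emph{Step 4: asymptotics.} We treat $t\to+\infty$; the other end is analogous. Let $z_+$ be the limit of $z_0$. By \eqref{wave}, the wave of the corresponding equilibrium is $e^{Mx+\tau t}h$ with $\beta+\tau=O(\delta)$. It gives a solution of \eqref{split} whose data $z_*,r_*,R_*$ are independent of $t$, with $z_*\to z_+$ and $r_*,R_*\to0$.

For $t\ge t_1=C/\delta$, \eqref{shadow} keeps $z$ in a small fixed neighborhood of $z_+$. There $Q>0$, so \eqref{Phi} is a smooth function of $j^2U$, and
\[
\|r-r_*\|_t\le o(1)\sup_{[t,t+1]}|z-z_*|+C[R-R_*]_t .
\]
Let $\mathcal Z$ and $\mathcal E$ be the suprema over $t\ge t_1$ of $|z-z_*|$ and $\|r-r_*\|_t$, each multiplied by the bounded weight $e^{c\delta\min(t-t_1,L)}$, with $c>0$ small. The last inequality and \eqref{lip} give $\mathcal E\le C+o(1)(\mathcal Z+\mathcal E)$. Variation of constants at the hyperbolic point $z_+$ gives $\mathcal Z\le C+C\mathcal E$. So both are bounded independently of $L$.

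It follows that $z-z_*$, $r-r_*$ and $R-R_*$ are $O(e^{-c\delta t})$. Integrating, we see that $\log(|Z|/|Z_*|)$ converges at the same rate to a bounded constant. Since $\delta\ge\e$, this proves \eqref{asym}.

\emph{Step 5: the crest.} The equation is invariant under $t\mapsto-t$ combined with a shift of the phases of $h_1$ by $\pi$. We restrict $\mathcal K$ to invariant functions. In Step 2 we solve for $z$ on $t\ge0$ with $z(0)\in\{A_1=A_2'=0\}$, treating $\kappa^2/\e$ as an additional unknown, and extend by symmetry. The transversality in Lemma \ref{crest} says exactly that this linearized problem is invertible. The number $M$ now depends continuously on $r$, and the rest of the proof is unchanged.
\end{proof}

Rescale the wave of the packet $(b_0,0)$ so that $\lambda=1$, call its profile $h_*$, and put
\[
W_\eta=e^{\eta\cdot(x,t)}h_*(|\eta|y),\qquad\eta\in\R^2\setminus\{0\}.
\]
A \emph{chain} from $\eta$ to $\eta'$ is a finite sequence of dilated connections $u(k\,\cdot)$ that starts at $W_\eta$ and ends at $W_{\eta'}$, each connection beginning with the wave at which the previous one ends. Here waves are identified up to nonzero multiples and linear isometries of $y$.

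\begin{lem}[Chains]\label{chains}
There is $\e_0>0$ such that for $0<|p-2|<\e_0$ and $2\le\Gamma\le\Gamma'\le2\Gamma$ there are chains
\[
(1,-\Gamma)\to(1,\Gamma),\quad(1,\Gamma)\to(1,-\Gamma),\quad(1,-\Gamma)\to(1,-\Gamma'),\quad(0,-1)\to(0,-2).
\]
Each has at most $C\log\Gamma$ connections, with constant $C$ and dilation factors $k\in[1/2,4\Gamma]$. The constant $C$ depends only on $p$.
\end{lem}

\begin{proof}
We claim the following for small $\e$. If $\eta=(M,\tau)$ with $M\ge0$, $\tau<0$ and $\tau^2\ge a^2\e|\eta|^2/3$, and if $|d|\le d_*$, then there is a chain of bounded length and with bounded constants from $\eta$ to $\eta'=(M,\tau')$, where $\tau'<0$ and $|\eta'|^2=(1+\e d)|\eta|^2$.

Suppose not, and take a sequence of counterexamples with $\e\to0$ and constants tending to infinity. Rescale so that $W_\eta$ is the wave of the packet $(b_0,0)$. Along a subsequence $d$ converges and $(1-M^2)/\e\to\gamma$. By \eqref{wave}, the limiting rate is $\lim\tau^2/\e\ge a^2/3$. Lemmas \ref{cycle} and \ref{persist} give a chain ending at the wave of the packet $(b_0,d)$. By local uniqueness this is the dilation of the initial wave by $\sqrt{1+\e d}$. This contradiction proves the claim.

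In the same way, the crest gives for small $\e$ a connection from $(1,\tau_c)$ to $(1,-\tau_c)$, where $0<\tau_c<1$ and $\tau_c^2\ge a^2\e(1+\tau_c^2)/3$. For the same $\gamma$, the system \eqref{ODE} for the single packet $(b_0,0)$ is linear. Its solution of $\cosh$ type runs from a source to a sink on $S^1$, so it is a good orbit. Applying Lemma \ref{persist} with the value of $M$ given by the crest, we get a connection from $(1,-\tau_c)$ to $(1,\tau_c)$.

Iterating the claim, we can join any two vectors $(1,-\tau)$ with $\tau_c\le\tau\le2\Gamma$ in at most $C\log\Gamma$ steps. We can also join $(0,-1)$ to $(0,-2)$. Reflection in $t$ gives the corresponding chains of growing waves. Concatenating these with the two connections above completes the proof.
\end{proof}

\section{Gluing and proof of Theorems \ref{main} and \ref{rough}}\label{proofs}

\begin{proof}[Proof of Theorem \ref{main}]
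It suffices to treat $n=n_0$, since we can add variables on which nothing depends. Fix $p$ as in Lemma \ref{chains}. Constants may now depend on $p$.

\emph{Step 1: layers.} Let $u_0$ be a connection dilated by $k$, and let $T$ be large. Let $\chi$ be a smooth function of $k|t|-T$, equal to $1$ for $k|t|\le T$ and to $0$ for $k|t|\ge T+1$. Write $\sigma[u]=|\nabla u|^{p-2}\nabla u$. For $\pm t\ge0$ put
\[
u=\chi u_0+(1-\chi)W_\pm,\qquad
\sigma=\chi\sigma[u_0]+(1-\chi)\sigma[W_\pm]-\nabla_y\Delta_y^{-1}\varphi,
\]
where $\varphi=\nabla\chi\cdot(\sigma[u_0]-\sigma[W_\pm])$. The function $\varphi$ is symmetric, so it has mean zero on the torus. Thus $\sigma$ is well defined and $\dv\sigma=0$.

Near the support of $\nabla\chi$ the equation is nondegenerate, and elliptic estimates extend \eqref{asym} to all derivatives. By Lemma \ref{metric}, $u$ is $p$-harmonic for a smooth metric which is Euclidean outside $\{T\le k|t|\le T+1\}$ and satisfies
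\begin{equation}\label{small}
|D^m(g-I)|\le C_mk^me^{-T/C}\qquad\text{for all }m\ge0 .
\end{equation}
We call this a \emph{layer}. It joins two exact waves across a slab of thickness at most $CT/k$. Across the slab their amplitudes differ by a factor at most $e^{CT}$. Translating and multiplying by constants, we can stack the layers of a chain.

\emph{Step 2: the function $u$.} We proceed in the direction of increasing $t$, in stages $j\ge j_0$. In stage $j$ let
\[
M=2^j,\qquad\Gamma=j^2,\qquad T=2^j/j^2,\qquad\eta_j=(M,-\Gamma M).
\]
Where $u$ is a wave, call $\log\max_y|u(0,y,t)|$ its \emph{level}. A chain of Lemma \ref{chains}, dilated by a factor at least $M$, occupies a thickness $O(j^{-2}\log j)$. It changes the level by $O(T\log j)=o(M)$.

Stage $j$ starts with a multiple of $W_{\eta_j}$ at a level between $-12M$ and $-11M$. Fix an integer $L\ge21n/\e$, and perform the following four operations $L$ times:
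\begin{enumerate}
\item follow the wave $W_{\eta_j}$ down to the level $-20M$;
\item insert the chain from $\eta_j$ to $(M,\Gamma M)$;
\item follow this wave up to the level $-10M$;
\item insert the chain from $(M,\Gamma M)$ to $\eta_j$.
\end{enumerate}
Then descend once more to the level $-20M$.

Next we double $\eta_j$. Take the chain $(0,-1)\to(0,-2)$, dilate it by $|\eta_j|$, and rotate it in the $(x,t)$ plane so that it leads from $\eta_j$ to $2\eta_j$. Its layers have slope $1/\Gamma$. We leave an interval of length $1/\Gamma$ on the $t$-axis before and after it, so that for $|x|\le1$ it does not overlap the horizontal layers. This lowers the level by $3M+o(M)$. Finally we insert the chain from $2\eta_j$ to $\eta_{j+1}$. The level is now $-23M+o(M)$, as required at the start of stage $j+1$.

Stage $j$ has thickness $O(j^{-2}\log j)$, which is summable. For large $j_0$ we may translate so that the stages fill an interval $[t_0,0)$ with $t_0>-1$. Continue the first wave to $t\le t_0$. For $t\ge0$ set $u=0$ and $g=I$.

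In stage $j$ we have $|u|+|\nabla u|\le e^{-8M}$ for $|x|\le1$. Hence $u\in C^1(\bar\Omega)$, its flux tends to zero as $t\to0$, and $u$ is $p$-harmonic in all of $\Omega$. The dilation factors in stage $j$ are at most $Cj^22^j$. So \eqref{small} shows that $g$ is smooth on $\bar\Omega$, and that $g\to I$ in $C^\infty(\bar\Omega)$ as $j_0\to\infty$.

\emph{Step 3: the function $v$.} Let $m_j=e^{-21\cdot2^j}$. Choose $\phi\in C^\infty(\bar\Omega)$, with $0\le\phi\le1$, which vanishes on $\p\Omega\cap\{t>-1\}$ but not on the whole face $t=-1$. Let $v$ be the $p$-harmonic function for $g$ with boundary values $u+m_{j_0}\phi$. Then $v\in C(\bar\Omega)$ by \cite[Chapter 6]{HKM}, and $v\in C^1(\Omega)$ by \cite{Tolksdorf2}. The difference $w=v-u$ is not identically zero, and $0\le w\le m_{j_0}$ by the weak comparison principle.

We show by induction that $w\le m_j$ from the start of stage $j$ onward. Put $r=1/|\eta_j|$. At the end of each descent to the level $-20M$ there is a slab of thickness $2r$ on which $|\nabla u|$ is comparable to $r^{-1}e^{-20M}e^{Mx}$. At the end of each ascent there is one on which it is comparable to $r^{-1}e^{-10M}e^{Mx}$. The two kinds alternate.

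If $p>2$ we pair each slab of the second kind with the preceding slab. If $p<2$ we pair it with the following one. In both cases we obtain $L$ successive pairs to which Lemma \ref{damp} applies, with $\vartheta=e^{-8\e M}$ and $m\le e^{-21M}=m_j$. For large $j_0$ each pair improves the bound on $w$ by the factor
\[
Cr^{-1}e^{-4\e M/(n+1)}\le e^{-\e M/n}.
\]
After stage $j$ we therefore have $w\le m_je^{-21M}=m_{j+1}$. This completes the induction. Hence $w=0$ for $t\ge0$, and \eqref{fail} holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rough}]
It suffices to treat $n=3$. We now take $W_\eta=e^{\eta\cdot(x,t)}\cos(|\eta|y)$. We will realize the four chains of Lemma \ref{chains}, for large $\Gamma$, by admissible pairs whose constants depend only on $p$. Each chain will have $O(\log\Gamma)$ layers. A layer of frequency $k$ will have thickness $O(1/k)$ and change the level by $O(1)$. All fluxes will have the form $\sigma=\curl\mathcal W$ with $\mathcal W$ locally Lipschitz.

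\emph{Changing the exponent.} For $u=e^{\Phi(x,t)}\cos ky$ take the potential
\begin{equation}\label{pot}
\mathcal W=k^{p-3}e^{(p-1)\Phi}\sin(ky)\,\nabla\Phi\times e_y .
\end{equation}
Then
\[
\sigma\cdot\nabla u=k^{p-2}e^{p\Phi}\Big(|\nabla\Phi|^2\cos^2ky+\big((p-1)|\nabla\Phi|^2+\Delta\Phi\big)\sin^2ky\Big).
\]
So the pair is admissible if $|\nabla\Phi|$ is comparable to $k$ and $|\Delta\Phi|\le\frac{p-1}2|\nabla\Phi|^2$. With $\Phi=Mx+\varphi(t)$, we can thus move $\tau=\varphi'$ along any interval on which $|(M,\tau)|$ is comparable to $k$. The waves $W_\eta$ always carry the potential \eqref{pot}.

\emph{Changing the frequency when $M=0$.} Let
\[
U=e^{-2t}\cos y+e^{-t}\cos x,\qquad\sigma_0=(U_x,4U_y,U_t).
\]
Each of the two terms contributes to $\sigma_0$ the curl of a periodic field of the same size as that term. For large $|t|$ we cut off the smaller term together with its potential. The resulting pair is admissible on bounded intervals of $t$, except near the critical points of $U$. These lie at $t=\log2$, $\cos x=-\cos y=\pm1$, and they are nondegenerate.

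Near a critical point choose affine coordinates $z$, centered there, in which $\sigma_0=\nabla U$. The field $\mathcal W_0(z)=\int_0^1\sigma_0(sz)\times sz\,ds$ has curl $\sigma_0$ and equals $\frac13\sigma_0\times z+O(|z|^3)$. For $|z|<r_0$ add $(f-1)\mathcal W_0$ to the potential, where $f=(|z|/r_0)^{p-2}$. In this ball the flux becomes
\[
\sigma=f\Big(\nabla U+\frac{p-2}3(\nabla U)^{\rm tan}+O(|z|^2)\Big),
\]
where ${\rm tan}$ denotes the component orthogonal to $z$. Since $|\nabla U|$ is comparable to $|z|$ and $1+\frac{p-2}3>0$, the pair is admissible for small $r_0$.

We have passed from $\cos y$ to $\cos x$. Exchanging $x$ and $y$ and dilating $y$, we can also pass from $\cos x$ to $\cos k'y$, uniformly for $k'\in[1/2,2]$. To join the pieces, note that the function $a(t)\cos ky$ with the potential $b(t)\sin(ky)\,e_y\times e_t$ is admissible on a compact interval whenever $a,b>0$ and $a',b'<0$. The same holds with $x$ in place of $y$. Any two such pairs can be joined, after multiplying the second by a small constant $c$ and its potential by $c^{p-1}$. We obtain a periodic layer $(U,\mathcal W)$ from $W_{(0,-1)}$ to a multiple of $W_{(0,-k')}$.

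\emph{Changing the frequency when $M$ is small.} Choose a smooth function $\psi$ which is constant near each critical point of $U$, such that $\psi-x$ is periodic and supported near these points. Take the function $e^{M\psi}U$ with the potential $e^{(p-1)M\psi}\mathcal W$. On the support of $\nabla\psi$ in the layer, $|\nabla U|$ is bounded below. So this pair is admissible for $0\le M\le M_0(p)$. At the two ends its potential differs from \eqref{pot} by a relative error $O(M)$, which we remove with a cutoff. We then adjust the exponent as above.

By scaling, a decaying wave of frequency $k$ can be given any frequency in $[k/2,2k]$, provided $M\le M_0k$. This gives the third and fourth chains. For the first, we halve the frequency until it is comparable to $1/M_0$, move $\tau$ through zero at fixed frequency, and continue with the reflected layers. For the second we do the same, starting from the growing wave.

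Steps 2 and 3 of the previous proof now apply, apart from the statements on smoothness. They give an admissible pair $(u,\sigma)$ on $\Omega$, which vanishes for $t\ge0$. Lemma \ref{metric} provides the metric. Since Lemma \ref{damp} holds for measurable metrics, we obtain a function $v$ satisfying \eqref{fail}.
\end{proof}

\end{document}
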